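# Locally distance-transitive graphs and pairwise transitive designs: a classification up to finitely many exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finite locally distance-transitive graphs, of all diameters, up to finitely many exceptions. This determines all those of sufficiently large diameter, all but finitely many distance-bitransitive graphs, and all but finitely many pairwise transitive designs.

## 1. Introduction

Graphs are finite, simple and connected. A graph is *locally $G$-distance-transitive* if, for every vertex $x$, the stabiliser $G_x$ is transitive on the vertices at each distance from $x$. Such a graph is distance-transitive or bipartite. The bipartite ones of diameter at most 4 are the incidence graphs of the connected *pairwise transitive designs*.

Two constructions are needed for the statement.

* The net $\mathcal N(q,m)$, $m\ge2$, has point set $\mathbb F_q^2\otimes\mathbb F_q^m$. Its blocks are the cosets of the subspaces $u\otimes\mathbb F_q^m$ with $u\ne0$.
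* Let $U,W,N$ be nontrivial elementary abelian $p$-groups. Let $f:U\times W\to N$ be biadditive, with $f(u,\cdot)$ and $f(\cdot,w)$ surjective for $u,w\neq0$. The bipartite graph $\Gamma(f)$ has parts $U\times N$ and $W\times N$, with $(u,a)\sim(w,b)$ when $a-b=f(u,w)$.

**Theorem A.** *With finitely many exceptions, every locally distance-transitive graph belongs to one of the following families.*

1. *Previously classified graphs: cycles; the examples of diameter at most 2; distance-transitive antipodal covers of complete graphs [GLP]; the subdivision graphs listed in [DD]; incidence graphs of pairwise transitive 2-designs [DP].*
2. *Hamming graphs; halved, folded and folded halved cubes; bilinear, alternating and Hermitian forms graphs; affine $E_6$ graphs.*
3. *Johnson, folded Johnson and Odd graphs.*
4. *Grassmann, dual polar, half dual polar and $E_{7,7}$ graphs; point graphs of Moufang hexagons and octagons; flag graphs of the polygons $PG(2,q)$, $W(2^e)$, $H(3^e)$.*
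5. *Inclusion graphs of the $j$- and $(j+1)$-subsets of a set, or subspaces of a vector space; incidence graphs of Moufang polygons.*
6. *Incidence graphs of the nets $\mathcal N(q,m)$.*
7. *Graphs $\Gamma(f)$, where either*
   * *(a) $U=W=\mathbb F_q^m$ and $f(u,w)=\varphi(u\cdot w)$ for an additive surjection $\varphi:\mathbb F_q\to N$; or*
   * *(b) $U=W=N=\mathbb F_q$ and $f(u,w)=uw-cu^\sigma w^\tau$ is a generalised twisted field.*

The graphs in 1–6 are well known to be locally distance-transitive. A direct check shows that $\Gamma(f)$ is so if the autotopism group of $f$ is transitive on the nonzero elements of each of $U,W,N$. Section 6 shows that this condition is necessary for large graphs.

**Corollary B.** *Consider connected pairwise transitive designs with a non-incident point-block pair, at least three points on a block, and at least three blocks on a point. Up to duality and finitely many exceptions, each is a 2-design listed in [DP], a classical generalised quadrangle, the design of points and one family of solids of $Q^+(7,q)$, a net $\mathcal N(q,m)$, or a design in family 7.*

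**Corollary C.** *There is an absolute constant $d_0$ such that every locally distance-transitive graph of diameter at least $d_0$ is a cycle or lies in families 2–5. If it is not vertex-transitive, it is an inclusion graph of subsets or subspaces.*

Both corollaries are read off from Theorem A. The proof uses the classification of finite simple groups. I do not determine the finite exceptional set.

### Previous work

Devillers, Giudici, Li and Praeger [DGLP] asked for the classification of pairwise transitive designs, calling it "probably very difficult". The 2-designs were classified by Devillers and Praeger [DP], building on Kantor [Ka]. The case of a vertex of valency two is in [DD]. Godsil and Shawe-Taylor [GS] asked whether the known distance-biregular graphs exhaust the possibilities in any sense; [FILM] gives the current examples. Theorem A answers this, up to finitely many graphs, under local distance-transitivity.

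The classification of primitive distance-transitive graphs is still unfinished for groups of Lie type [vB, Hua]; Huang [Hu] treats diameter three. Imprimitive distance-transitive graphs over the *known* primitive graphs are determined in [GLP, ILPP, AH1, AH2, A1, A2].

The main new content here is the case of graphs that are not vertex-transitive (Sections 5 and 6). It depends on Theorem 3, which says that only finitely many primitive distance-transitive graphs are unknown. For bounded Lie rank that theorem goes back to Seitz's method [Se]; compare [BCN, §10.9]. For large classical groups it overlaps with N. Inglis's unpublished Cambridge thesis, which I do not use. I know of no published proof of the whole statement, so a direct one is included. Sections 4 and 5.4 give short proofs of the finiteness statements we need in the cases studied in [A1, A2].

## 2. Tools

*Large* means that the number of vertices exceeds a suitable absolute constant. Logarithms are to base 2. Notation for distance-regular graphs follows [BCN].

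**(T1)** A distance-regular graph with $v$ vertices, valency at least 3 and diameter $d$ satisfies $d\le5\log v$ [Py]. If $d\ge4$ and $c_2>1$, then $c_3\ge\frac32c_2$ [BCN, 5.4.1].

A nontrivial partition preserved by a distance-transitive group on such a graph is the bipartition or the set of antipodal classes, called *fibres*. The antipodal quotient is primitive if the graph is non-bipartite or $d$ is odd. Cycles of length less than $d$ in the quotient lift to cycles. Halving and folding, at most once each, produces the primitive *core* [BCN, §4.2].

**(T2)** Let $G$ be primitive and distance-transitive on a large graph of valency and diameter at least 3. Then the graph is a Hamming graph, or $G$ is affine or almost simple [PSY]. In the affine case the graph is in family 2 [vB]. If the socle is alternating [LPS], linear [vBC], or of Lie type with parabolic stabiliser [BCN, Ch. 10], the graph is in family 3 or 4 and the action is the natural one.

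**(T3)** [AH2] A large imprimitive distance-transitive graph whose core has diameter at least 3 and lies in families 2–4 is itself in families 2–5. If it is not bipartite, it is $J(2m,m)$ or the halved $2m$-cube.

**(T4)** (Hering; see [Li2].) For large $p^d$, a subgroup of $GL_d(p)$ transitive on nonzero vectors either lies in $\Gamma L_1(p^d)$ or has a normal subgroup $S=SL_a(q)$, $Sp_a(q)$ or $G_2(q)$ acting naturally. Here $q^a=p^d$ and $a\geq 2$, and the quotient by $S$ is soluble with $p$-part at most $d$.

We also use the list of 2-transitive groups. In particular, the degree of a 2-transitive action with large socle of Lie type in characteristic $p$ is $1\bmod p$, except for the degrees $2^{a-1}(2^a\pm1)$ of $Sp_{2a}(2)$.

**(T5)** (See [BVM, Ch. 11], [Li2], [Sk].) Up to complementation, a large graph with a primitive rank 3 group $G$ is one of the following. In affine cases write $G=V\rtimes G_0$.

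* **(G1)** The triangular graph $T(n)$, with socle $A_n$; or, with a parabolic action, the line Grassmannian of a projective space, a polar graph (including classical quadrangles and their duals), $D_{5,5}(q)$ or $E_{6,1}(q)$.
* **(G2)** The $n\times n$ grid, with socle $T\times T$ or with $G_0$ imprimitive; or the bilinear forms graph $H_q(2,m)$, with $G_0$ preserving the tensor decomposition.
* **(G3)** $VO^\pm_{2m}(q)$ with $m\geq2$ (other than $VO_4^+$), $VSz(q)$, the alternating forms graph $A(5,q)$, or $VD_{5,5}(q)$. Here $G_0$ has an irreducible quasisimple normal subgroup $S$. It is $\Omega^\pm_{2m}(q)$, $SU_m(q)$ or $\mathrm{Spin}_7(q)$ in the first case, and of type $Sz$, $SL_5$, $D_5$ in the others.
* **(N1)** A graph on nonsingular points or quadratic forms, for a classical group over a field of order at most 8.
* **(N2)** A graph with $G_0\le\Gamma L_1(v)$.

Call the graphs in (G1)–(G3), but not their complements, *geometric*. Call a graph *dense* if its valency is at least $v/(2\log v)$. The known subdegrees show that every large non-geometric primitive rank 3 graph is dense.

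The grid, $H_q(2,m)$, $VO^+_{2m}(q)$, $A(5,q)$ and $VD_{5,5}(q)$ have *Latin square type*: $v=n^2$ and the valency is $(Q+1)(n-1)$, where $Q=1,q,q^{m-1},q^2,q^3$ respectively. By the ratio bound their cliques and cocliques have at most $n$ vertices.

**Lemma 1.** *In a large dense primitive strongly regular graph, $\mu\ge v/(5\log^2v)$. If no edge joins vertex sets $X$ and $Y$, then $\min(|X|,|Y|)\le2v^{3/4}\log v$.*

*Proof.* By the absolute bound, the nontrivial eigenvalues $\theta,\tau$ have multiplicity at least $\sqrt v$. Taking the trace of the squared adjacency matrix gives $|\theta|,|\tau|\le v^{3/4}$. Now use $v\mu=(k-\theta)(k-\tau)$ and the expander mixing lemma. ∎

**Lemma 2.** *Let a group of collineations of a translation plane of order $n$ fix two components, and induce on one of them a group containing $S$ as in (T4). Then $S=SL_2(q)$ and $n=q^2$.*

*Proof.* A nontrivial $p$-element fixes nonzero vectors in both components. Its fixed structure is therefore a proper subplane, of order at most $\sqrt n$. But a long root element of $S$ fixes more than $\sqrt n$ vectors unless $a=2$. ∎

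## 3. Primitive graphs

**Theorem 3.** *Let $G$ be primitive and distance-transitive on a large graph $\Gamma$ of valency and diameter at least 3. Then $\Gamma$ is in families 2–4. If $G$ is almost simple of Lie type, its action is parabolic.*

By (T2), we may assume that the socle $L$ is of Lie type and not linear, and that $H=L_x$ is not parabolic. We must bound $|L|$. By (T1), the permutation rank satisfies
$$\rho\le1+5\log|L|.\tag{1}$$

### 3.1 The Lie rank is bounded

Let $L$ be symplectic, unitary or orthogonal, with natural module $V=F^n$, where $|F|=p^e$. Suppose $n$ is large. All estimates below are uniform in $F$.

Since $v\le\rho|G_x|$, we have $|H|\ge|L|^{1/2-o(1)}$. Non-geometric maximal subgroups in Aschbacher's sense have order less than $|F|^{3n}$ or at most $(n+2)!$ [Li1]. The orders of the remaining subgroups [KL, Ch. 4] leave these possibilities for the vertices:

* (i) nonsingular points;
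* (ii) quadratic forms, with $L$ symplectic in characteristic 2;
* (iii) nondegenerate $s$-spaces with $2\le s<n/10$;
* (iv) decompositions $V=V_1\oplus V_2$ with both dimensions at least $n/10$, quadratic extension field structures, or structures over a subfield of index 2.

In (i) and (iii), with $s=1$ in (i), we use Witt's lemma in the following form. Any enlargement of a subspace to a formed space of dimension at most $3s$, possibly degenerate, can be realised in $V$. Isometries between such subspaces are induced by $L$, since there is room to correct the determinant and spinor norm.

**Case (i).** Represent vertices by vectors of one fixed norm. Let some adjacent pair have inner product $\alpha$. Given vertices $\langle u\rangle,\langle w\rangle$, adjoin a vector $t$ of that norm with $(u,t)=(w,t)=\alpha$. It gives a common neighbour, so the diameter is at most 2.

**Case (ii).** Fix a vertex $Q$. The others are $Q_u=Q+(\cdot,u)^2$, where $u\ne0$ and $Q(u)=\beta^2+\beta$ for some $\beta$. The $L$-orbit of $(Q,Q_u)$ depends only on $Q(u)$. Let the value $\alpha$ give adjacency. Choose $t\ne0,u$ with $Q(t)=\alpha$ and $(t,u)=\beta$. Then $Q_u(t+u)=\alpha$, so $Q_t$ is adjacent to both $Q$ and $Q_u$. Again the diameter is at most 2.

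**Case (iii).** For a neighbour $x$ of $y$, write $x+y=y\perp X(x)$ and put $j=\dim X(x)$. Then $\dim(x\cap y)=s-j$.

Let $x,x'$ be neighbours of $y$, possibly equal. Fixing $y$ pointwise, move $x'$ to a neighbour $z$ with $X(x)\cap X(z)=0$. The pairing $\beta$ between $X(x)$ and $X(z)$ can be prescribed arbitrarily, and $x\cap z=x\cap x'\cap y$.

If $j=s$, the pairing between $x$ and $z$ is arbitrary. Giving it rank 0, 1 and 2 produces three orbits of pairs at distance 1 or 2, which is impossible.

Let $j<s$. We can choose $x'$ with $x'\cap y\ne x\cap y$, since otherwise connectivity would give a nonzero subspace common to all vertices. Then $\dim(x\cap z)<s-j$, so $d(x,z)=2$ for every $\beta$.

If $j\ge2$, move $x$ instead by an isometry that fixes $y$ and a hyperplane of $X(x)$ pointwise, but moves $X(x)$. This gives a neighbour $z'$ of $y$ with $\dim(x\cap z')=s-1>s-j$. So there are two orbits at distance 2, a contradiction.

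If $j=1$, then $x+z=y\perp\langle t,t'\rangle$, where $t,t'$ span $X(x),X(z)$ and $(t,t')=\beta$. Suppose some isometry of $y$ moves $x\cap y$. Using it to choose $x'$, we get $(t',t')=(t,t)$. Then $x+z$ is degenerate for one value of $\beta$ and nondegenerate for another. Otherwise the isometry group of $y$ is reducible, so it is $O_2^+(2)$ or $O_2^+(3)$. The Gram determinant of the 4-space $x+z$ is then a similarity invariant, and it differs for $\beta=0,1$. In both cases there are two orbits at distance 2.

**Case (iv).** Each vertex $x$ determines, equivariantly, an algebra
$$A_x=F\oplus Fa\subseteq\operatorname{End}_{\mathbb F_p}(V).$$
Here $a$ is a projection, a generator of the extension field, or a semilinear involution. It is linear over a subfield $F_0$ of index at most 2, and $|\ker(a-\lambda)|\le|F|^{0.9n}$ for all $\lambda\in F$.

Let $E(x,y)\subseteq\overline{\mathbb F}_p$ be the set of eigenvalues of the elements of $A_x+A_y$. It depends only on the $G$-orbit of $(x,y)$, and $|E(x,y)|\le ne|F|^4$.

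Put $m=\lfloor n/100\rfloor$. There are vectors $w_1,\dots,w_m$ such that the $w_i$ and $aw_i$ form a basis of a totally singular subspace $Z$. Indeed, suppose $i<m$ pairs span $Z_i$. The conditions on the next vector $w$ are $4ie$ linear and at most $3e$ quadratic homogeneous equations over $\mathbb F_p$. Warning's second theorem gives at least $|F|^{n-4i-6}$ solutions. At most $|F|^{0.9n+2i+2}$ vectors have $w,aw$ dependent modulo $Z_i$, so the choice can be made.

For any $h\in M_m(F_0)$, define $g\in SL(Z)$ by
$$gw_i=w_i,\qquad g(aw_i)=aw_i+\sum_lh_{li}w_l.$$
It extends to an element of the quasisimple classical group. The map $gag^{-1}-a$ acts as $h$ on the $F_0$-span of the $w_i$. Hence the sets $E(x,y)$ cover the extension of $F_0$ of degree $m$, and
$$\rho\ge|F|^{m/2-4}/(ne).$$
This contradicts (1) for large $n$.

### 3.2 The field is bounded

Now let the Lie type be fixed and the field size $q$ be large. By (1), $L$ has permutation rank $q^{o(1)}$.

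Let $B=UT$ be a Borel subgroup and $W$ the Weyl group. By Mackey's formula, every irreducible character occurs in $1_U^L$ at most $|W|$ times. So the number $R=\langle1_H^L,1_U^L\rangle$ of $(U,H)$ double cosets is $q^{o(1)}$. Consequently $H$ has at most $R$ orbits on Borel subgroups. Also, for every $B$, we may choose $T$ so that
$$H\cap B=(H\cap U)T_0,\qquad T_0\leq T,\quad |T:T_0|\le R.$$

For large $q$ we have $U/\Phi(U)=\bigoplus X_\alpha$, indexed by the simple relative roots. Each $X_\alpha$ is a field, and $T$ induces a subgroup of bounded index in $\prod X_\alpha^\times$. Thus the $X_\alpha$ are irreducible and pairwise non-isomorphic $\mathbb F_pT_0$-modules.

Choose $B$ to contain a Sylow $p$-subgroup of $H$. Let $P\supset B$ be the minimal parabolic for $\alpha$, and use bars for the action on $\Omega=P/B$. Two members of $\Omega$ conjugate under $H$ are conjugate under $H\cap P$. So $\bar H=\overline{H\cap P}$ has at most $R$ orbits on $\Omega$. Each of its point stabilisers has order at least $|\bar T|/R$. Hence $|\bar H|\ge|\bar B|/R^2$.

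In types $PSL_2$, $PSU_3$, $Sz$, ${}^2G_2$ over $\mathbb F_t$, a Borel subgroup has order of magnitude $t^2,t^5,t^3,t^4$. Subgroups that neither contain the socle nor lie in a Borel subgroup have order $O(t^{3/2})$, $O(t^4)$, $O(t^{5/3})$, $O(t^3)$ respectively. So $\bar H$ contains the socle or has index at most $R^2$ in a Borel subgroup. In the latter case the irreducibility above shows that it contains the whole unipotent radical.

In either case $\bar H$ contains a Sylow $p$-subgroup of $\bar P$. Therefore $H\cap U$ projects onto every $X_\alpha$. As these modules are non-isomorphic, it covers $U/\Phi(U)$, and $U\le H$. Tits's lemma gives $O_p(H)\ne1$. The Borel–Tits theorem and the maximality of $G_x$ now make $H$ parabolic, a contradiction. ∎

## 4. Antipodal covers and non-bipartite graphs

**Proposition 4.** *Only finitely many antipodal distance-transitive graphs of diameter 4 or 5 have a primitive quotient.*

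*Proof.* We use the path-lifting method of [vBB]. Let the quotient $\Sigma$ be large, with parameters $(v,k,\lambda,\mu)$, and let the fibres have size $\ell\ge2$. Let $M$ be the set of common neighbours of nonadjacent vertices $x,z$ of $\Sigma$. Fix a lift $\tilde x$.

If $d=4$, the endpoints of the lifted paths $x,w,z$ split $M$ into $\ell$ equal parts with no edges between them. On functions summing to zero on each fibre, the adjacency operator has trace zero and satisfies $A^2=\lambda A+k$. If $\lambda>0$, its eigenvalues must therefore be integers, so
$$k=u(u+\lambda)\quad\text{for a positive integer }u.\tag{2}$$

If $d=5$, then $z$ has at least $b_2\ge c_3\ge\mu$ neighbours that are neither in $M$ nor adjacent to $M$. Call such neighbours *undominated*.

Lemma 1 excludes both cases for dense $\Sigma$, so $\Sigma$ is geometric. Both cases are also excluded whenever $M$ is connected and there are no undominated neighbours. This is immediate for $T(n)$ and for polar spaces of rank at least 3.

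Next consider the line Grassmannian, $D_{5,5}$ and $E_{6,1}$, and the affine graphs $H_q(2,m)$, $A(5,q)$ and $VD_{5,5}$. In each triple, the lines through $z$ form respectively a Segre geometry, the line Grassmannian of $PG(4,q)$, and $D_{5,5}$. Two neighbours of $z$ are adjacent when their lines are equal or collinear in this geometry. The vertex $x$ determines a hyperbolic quadric $Y$ in it, and each point outside $Y$ is collinear with a maximal singular subspace of $Y$.

In the first three cases $M$ is a copy of $Y$. In the last three it is $Y$ minus a nondegenerate hyperplane section; this set is connected and meets every maximal singular subspace. So these cases are excluded. For $VO^\pm_{2m}(q)$ of Witt index at least 2, $M$ is likewise the complement of a nondegenerate hyperplane section in the quadric, and is connected and dominating.

*Quadrangles of order $(s,t)$, including grids.* There are no undominated neighbours, so $d=4$. Equation (2) becomes $u(u-1)=s(t+1-u)$, whence $2\le u\le t$. Thus $\Sigma$ is not a grid, and $s,t$ are powers of one prime. It follows that $u=as$ or $as+1$ with $a\geq1$, and that $s\mid t$. Substitution gives $a\equiv-1$ or $0\pmod s$ respectively. So $u\ge s(s-1)$ and $t>s^2$, which is impossible.

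*The graphs $VO_4^-(q)$ and $VSz(q)$.* Here $k=(q^2+1)(q-1)$, $\lambda=q-2$ and $\mu=q^2-q$. The neighbours of $z$ form $q^2+1$ disjoint cliques, each meeting $M$ at most once. So there are $q^2-1<\frac32\mu$ undominated neighbours, and (T1) excludes $d=5$.

For $d=4$, the number $\lambda^2+4k=q^2(4q-3)$ is a square. So $q$ is odd and $S=\Omega_4^-(q)$. The group $G_{\tilde x}$ embeds with index at most $\ell\le\mu$ in the stabiliser of $x$ induced on $\Sigma$. Since $S$ has minimal degree $q^2+1$, it lies in $G_{\tilde x}$ and fixes the fibre over $x$ pointwise. Thus $\ell-1\le|G_{\tilde x}:S|=O(q\log q)$.

However, $S_z\cong PSL_2(q)$ is transitive on $M$, with cyclic stabiliser of order $(q+1)/2$. Proper subgroups containing this stabiliser have order at most $q+1$. So the parts of $M$ have size at most 2, and $\ell\ge\mu/2$, a contradiction. ∎

Theorem A now follows for non-bipartite graphs. Primitive graphs are in family 1 or covered by Theorem 3. Antipodal graphs are in family 1 if $d\le3$, are covered by Proposition 4 if $d=4,5$, and by Theorem 3 and (T3) if $d\ge6$.

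## 5. Bipartite graphs with a primitive half

Let $\Gamma$ have parts $P$ (points) and $B$ (blocks), and let $G$ preserve the parts. Each block has $k$ points and each point lies on $r$ blocks. The halved graphs $\Gamma_P,\Gamma_B$ are $G$-distance-transitive.

If $\min(k,r)\le2$, or if a halved graph is complete, then $\Gamma$ is in family 1. For the rest of the paper assume that neither holds and that $\Gamma$ is large.

**Lemma 5.**

1. *Blocks are distinct maximal cliques of $\Gamma_P$, and $G$ is faithful on each part. Distinct intersecting blocks meet in a constant number of points.*
2. *Each halved graph is primitive or antipodal. If one is antipodal, its vertices have even eccentricity in $\Gamma$. If both are antipodal, then $\Gamma$ is distance-regular and antipodal of even diameter.*
3. *(Compare [DGLP].) If a normal subgroup is transitive on $P$ but not on $B$, then $\Gamma$ has diameter 4. The orbits on $B$ are $r$ parallel classes, permuted 2-transitively by $G$, and blocks in different classes meet.*

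*Proof.* Every vertex has eccentricity at least 4. So $b_2,b_3>0$ from either side, which with local distance-transitivity gives part 1.

The halved graphs contain triangles, so they are primitive or antipodal. Suppose $\Gamma_P$ is antipodal and a point $x$ has odd eccentricity. Two points on a block farthest from $x$ would be both collinear and mutually antipodal, which is impossible.

If both halves are antipodal, all eccentricities therefore equal some $2m$. Use unprimed intersection numbers for a point and primed ones for a block. Then $b_{2m-1}=b'_{2m-1}=1$. Counting geodesics of odd length from both ends gives, for $1\le i<m$, the relations [GS]
$$b_{2i-1}b_{2i}=b'_{2i-1}b'_{2i},\qquad c_{2i}c_{2i+1}=c'_{2i}c'_{2i+1}.$$
Put $\delta_i=c_i/(b_i+c_i)-c'_i/(b'_i+c'_i)$. The relations show that the sign of $\delta_i$ alternates for $1\le i\le2m-1$. But $\delta_1=1/k-1/r$ and $\delta_{2m-1}=-\delta_1$. So $k=r$ and all $\delta_i$ vanish, proving part 2.

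In part 3 the orbits are the fibres of $\Gamma_B$. Each consists of disjoint blocks covering $P$, so by connectivity it contains two blocks at distance 4. Hence $\Gamma_B$ is complete multipartite, and blocks have eccentricity 4 by part 2. The assertions follow. ∎

In this section assume that $G$ is primitive on $P$. Its action is given by Theorem 3 or (T5). The use of maximal cliques follows Hemmeter [He].

### 5.1 Almost simple groups

The graph $\Gamma_P$ is not a flag graph, since that would give $r=2$. In all other listed actions the socle $L$ is primitive on $P$. By Lemma 5(3), it is transitive on $B$.

**Suppose $\Gamma_P$ is geometric or has diameter at least 3.** The blocks form an $L$-orbit of maximal cliques.

* Odd graphs have no triangles.
* Johnson graphs, Grassmann graphs and generalised polygons give family 5.
* For the folded $J(2m,m)$, blocks correspond to $(m-1)$-subsets. The ranks on $P$ and $B$ would be $\lfloor m/2\rfloor+1$ and $m$. But these ranks differ by at most one.
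* In a polar space of rank at least 3, blocks are maximal singular subspaces. Constant nonzero intersection size forces one family in a hyperbolic quadric of rank 3 or 4. These give a Grassmann case and the dual polar graph $D_4(q)$.

In the remaining cases the block stabiliser is a maximal parabolic, so the action on $B$ must also occur in (T2) or (T5). In Bourbaki numbering the nodes are as follows.

| $\Gamma_P$ | Nodes of maximal cliques | Permitted nodes |
|---|---|---|
| dual polar, rank $n\ge3$ | $n-1$ | $1,n$ |
| $D_{n,n}$, $n\ge5$ | $n-3,\ n-1$ | $1,n-1,n$ |
| $E_{6,1}$ | $2,5$ | $1,6$ |
| $E_{7,7}$ | $2,3$ | $7$ |

Only the dual polar graph $\Gamma=D_n(q)$ results.

**Suppose $\Gamma_P$ is non-geometric of diameter 2.** By symmetry we may assume that $\Gamma_B$ is either primitive and non-geometric of diameter 2, or antipodal of diameter 2 or 3.

Let $\Gamma_B$ be primitive. If both actions are in (G1), a block is a nontrivial $G_y$-orbit, for some $y\in B$, that is a coclique of the geometric graph. This is plainly impossible for pairs. In the parabolic case the orbit contains a Schubert cell of positive dimension, and hence two collinear points, so it is impossible there too.

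If either action is in (N1), the field is bounded and both actions are on points or quadratic forms. By Witt's lemma, each nontrivial $G_y$-orbit on $P$ has at least $c|P|$ elements, for an absolute $c>0$. This contradicts Lemma 1 applied to the complement of $\Gamma_P$, which is dense.

Let $\Gamma_B$ be antipodal. Then $G$ is 2-transitive on its fibres. Comparing the lists, $L$ is $A_n$, $PSL_n(q)$ or $Sp_{2n}(2)$, acting on pairs, lines or nonzero vectors in $P$. A fibre stabiliser is the stabiliser of a letter, a point or hyperplane, or a quadratic form. It has two orbits on $P$, one of which is the union of the blocks in the fibre.

If $\Gamma_B$ has diameter 2, this union is all of $P$, a contradiction. If it has diameter 3, the union induces in the geometric graph a complete multipartite graph with parts of size $k\ge3$. But each of the orbits just described either is a clique, or contains an edge and a vertex adjacent to neither end. This is again a contradiction.

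### 5.2 Product type

If $\Gamma_P$ is a Hamming graph, the blocks are its lines and its diameter is $r\ge3$. Lines at distance 4 in $\Gamma$ may be parallel or skew, contradicting transitivity.

Otherwise $\Gamma_P$ is the complement of a grid, and the socle is $T\times T$ with $T$ simple and 2-transitive. Blocks are graphs of permutations. A block meets its image under $(t,1)$ in $|\mathrm{Fix}(t)|$ points. Now $T$ has an element fixing exactly one point, by Jordan's theorem in a point stabiliser. It also has a nonidentity element fixing at least two, since it is not Frobenius. This contradicts Lemma 5(1).

### 5.3 Affine groups with $V$ intransitive on blocks

Identify $P$ with $V$, of order $v=p^d$. By Lemma 5(3), $\Gamma_P$ has diameter 2, and the blocks through 0 are subspaces $M_1,\dots,M_r$ permuted 2-transitively by $G_0$. Moreover $M_i+M_j=V$ for $i\ne j$, the union of the $M_i$ is not $V$, and the stabiliser of $M_1$ is transitive on the nonzero elements of $V/M_1$.

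In the Latin square cases the clique bound forces $|M_i|=n$. So the $M_i$ meet trivially and
$$r=Q+1\quad\text{or}\quad r=n-Q,\tag{3}$$
according as $\Gamma_P$ is the geometric graph or its complement.

**Type (N2).** Here 2-transitivity gives $r\le d+1$. The scalars in $G_0$ stabilising $M_1$ form a group of order at least $(v-1)/(2d(d+1))>\sqrt v$. This group is irreducible, a contradiction.

**Type (G3).** As $S$ is irreducible, it induces the socle of the 2-transitive group. Thus $S$ is $\Omega_6^+(q)$, $SL_5(q)$, $SU_3(q)$, $\Omega_4^-(q)$ or $Sz(q)$. The first two have $r=(q^4-1)/(q-1)$ and $r=(q^5-1)/(q-1)$, contrary to (3).

In the other cases the stabiliser of $M_1$ has a normal subgroup $R$ that is a Sylow $p$-subgroup of $S$. It acts trivially on the irreducible module $V/M_1$. So $M_1$ contains $[V,R]$, a tangent hyperplane of the unital or ovoid. The tangent hyperplanes cover $V$, a contradiction.

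**Type (G2).** If $\Gamma_P$ is the grid then $r=2$, which is excluded. If it is $H_q(2,m)$, we obtain $\mathcal N(q,m)$.

For the complement of $H_q(2,m)$, the degree $r=q(q^{m-1}-1)$ is divisible by $p$ and is not a prime power. The large nonabelian composition factors of $G_0$ come from subgroups of $P\Gamma L_2(q)$ or point-transitive subgroups of $P\Gamma L_m(q)$. So they are of Lie type in characteristic $p$. By (T4), $r=2^{a-1}(2^a\pm1)$. This gives $q^{m-1}-1=2q\pm1$, which bounds $v$.

For the complement of the grid, $r=n-1$. The $M_i$ and the two axes form a spread, and the stabiliser of an axis is transitive on its nonzero vectors. If it induces a subgroup of $\Gamma L_1(n)$, with $n=p^e$, then $|G_0|$ divides $2e^2(n-1)^2$. Hence $r-1=n-2$ divides $2e^2$, which bounds $n$. Otherwise Lemma 2 gives $n=q^2$, and all nonabelian composition factors of $G_0$ are $PSL_2(q)$. But $r=q^2-1$ is neither a prime power nor $q+1$.

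### 5.4 Affine groups with $V$ transitive on blocks

Now $V$ is regular on both parts, and the blocks are the translates of a set $D$. The involution $x\leftrightarrow D-x$ is an automorphism of $\Gamma$, so $\Gamma$ is distance-transitive. By (T3) we may assume that $\Gamma_P$ has diameter 2. We show that this is impossible for large $v$.

The stabiliser $K$ of $D$ is a complement to $V$, so $K\cong G_0$. It fixes no point, for otherwise $\Gamma$ would be an antipodal double cover of diameter 5, contrary to Proposition 4. Taking barycentres gives two consequences:

* $p$ divides $k$;
* no nontrivial normal subgroup of $K$ has an orbit on $P$ of length prime to $p$.

Indeed, such a subgroup would fix a point. That point is unique by irreducibility of $G_0$, so $K$ would fix it.

In particular $G_0$ has no nontrivial normal $p'$-subgroup, which excludes (N2). By connectivity $D$ spans $V$ affinely. The maximal cliques of the affine geometric graphs are proper affine subspaces, so $\Gamma_P$ is the complement of a geometric graph.

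In a Latin square case with $n>2Q$, we have $k\le n$ and $k(k-1)=c_2(n-1)(n-Q)$. This forces $c_2=1$ and $n-Q<k<n$. Since $p\mid k$, it also forces $Q\mid k$, a contradiction. Only $VO^\pm_{2m}(q)$ and $VSz(q)$ remain.

For $VO^\pm_{2m}(q)$, the set $D$ meets each coset of a totally singular subspace at most once, so $k\le q^{m+1}$. If $m\ge5$, the minimal degree of $S$ is at least $q^{2m-3}>k$ [KL, §5.2]. This is impossible because $S$ acts faithfully on $D$. If $m\le4$, then $q$ is large, and transitivity on nonsingular vectors gives $|G_0:S|\ge q-1>|\mathrm{Out}(S)|$. So $C_{G_0}(S)$ is a nontrivial normal $p'$-subgroup, a contradiction.

For $VSz(q)$ we have $k\le q^3$. A proper subgroup of $Sz(q)$ of index at most $q^3$ lies in a Borel subgroup, with index less than $q$. Let its odd part have order $t$. As the Borel subgroup is Frobenius, failure to contain its Sylow 2-subgroup would make this index at least $(t+1)(q-1)/t>q-1$. Thus $S$ has an orbit of odd length on $D$, a contradiction.

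## 6. Both halves antipodal

By Lemma 5, $\Gamma$ is distance-regular and antipodal, of valency $k$ and diameter $2m$. Let its fibres have size $\ell$.

### 6.1 Diameter at least 6

If $m\ge6$, then $\Gamma_P$ is $J(2m,m)$ or the halved $2m$-cube, by (T3). Its valency is $k(k-1)/c_2$. In the first case $k=m+1$ and the valency is $m^2$, which is impossible. In the second case the maximal cliques have size 4 or $2m$, so $k=2m$. Since $|B|=|P|$, all cliques of size $2m$ are blocks, and $\Gamma$ is a cube.

Proposition 4, applied to $\Gamma_P$, excludes $m=4,5$.

Let $m=3$; the vertex-transitive case is [AH1]. The quotient is the incidence graph of a 2-transitive symmetric $(v,k,\lambda)$ design, with $c_2=\lambda$ and $c_3=k/\ell$.

Suppose $\lambda=1$. On functions summing to zero on fibres, $A^3=(2k-1)A$. The trace of $A^2$ on the point side gives $2k-1\mid(\ell-1)kv$. Since $4v=(2k-1)^2+3$, we get $2k-1\mid3(\ell-1)$. This is impossible when $\ell\mid k$ and $k\ge3$.

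Suppose $\lambda>1$. Then $k\ge2c_3\ge3\lambda$. By [Ka], the design consists of the points and hyperplanes of a projective space of dimension at least 3. The geodesics from a point to a non-incident hyperplane $h$ correspond to the edges of the connected point-hyperplane graph of $h$. Adjacent edges give geodesics differing by a 4-cycle. So all these geodesics have lifts with the same endpoints, forcing $\ell=1$.

### 6.2 Diameter 4: reduction to a biadditive map

The vertex-transitive case is [ILPP]; we do not assume a duality. Let $\mathcal P,\mathcal B$ be the sets of point and block fibres. Each has size $k$, and $c_2=k/\ell$. The group $G$ is 2-transitive on each set and transitive on $\mathcal P\times\mathcal B$. A nontrivial normal subgroup either is transitive on $P$ or has the fibres as its orbits, and likewise on $B$.

Let $K_1,K_2$ be the kernels on $\mathcal P,\mathcal B$, and put $N=K_1\cap K_2$.

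**Step 1: neither kernel equals $N$.** Suppose $K_2=N$. Then $Y=G^{\mathcal B}$ acts on $\mathcal P$, and the stabiliser $Y_0$ of a block fibre is transitive there.

If $Y$ is almost simple, its socle has index less than $k$, so both actions are faithful. Two large 2-transitive actions of equal degree are equivalent or are on points and hyperplanes. In neither case is $Y_0$ transitive.

If $Y$ is affine, then $k=p^d$ and (T4) applies to $Y_0$. A large group $S$ in (T4) has no proper subgroup of $p$-power index [Gu]. So every transitive action of $Y_0$ of $p$-power degree has degree at most $d<k$, a contradiction.

Thus $K_1$ is transitive on $B$ and, symmetrically, $K_2$ is transitive on $P$.

**Step 2: the group $N$.** If $N=1$, then $K_1$ centralises $K_2$ and so is semiregular on $P$. This gives $|K_1|\le\ell<|B|$, a contradiction. So $N\neq1$. As a group of covering transformations, $N$ is regular on each fibre. The fibre stabiliser is 2-transitive on the fibre. Hence $N$ is an elementary abelian $p$-group and $G$ is transitive on its nonidentity elements.

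**Step 3: two regular subgroups.** Put $A_i=C_{K_i}(N)$. On each point fibre $A_1$ induces the same group as $N$, so $A_1$ is elementary abelian.

Suppose $A_1=N$. Then the socle of $G^{\mathcal B}$ embeds as a normal subgroup of the transitive linear group induced on $N$. If this socle is abelian, it is a $p$-group because $\ell\mid k$, contradicting irreducibility. If it is nonabelian, it is the group $S$ of (T4), whose 2-transitive degrees are less than $|N|\le k$. This is also a contradiction.

So $A_1$ is regular on $B$, and similarly $A_2$ is regular on $P$.

**Step 4: coordinates.** Fix a flag $(x,y)$ and put $W=(A_1)_x$ and $U=(A_2)_y$. Then $A_1=W\times N$, $A_2=U\times N$ and $|U|=|W|=k$. Since $N$ is central in $A_1A_2$, commutation gives a biadditive map $f:U\times W\to N$. Labelling points and blocks by the two regular groups identifies $\Gamma$ with $\Gamma(f)$.

For $w\ne0$, the kernel of $f(\cdot,w)$ corresponds to $y\cap wy$, which has size $k/\ell$. So $f(\cdot,w)$ is surjective, and likewise $f(u,\cdot)$ for $u\ne0$.

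Finally $A_1A_2$ is transitive on flags. Hence the flag stabiliser $H$ is a group of autotopisms, faithful on $U\oplus W$ and transitive on the nonzero elements of each of $U,W,N$.

### 6.3 Determining the map

Let $\Lambda\cong N^*$ be the space of $\mathbb F_p$-bilinear forms $\lambda\circ f$. By Brauer's permutation lemma, $H$ is transitive on its nonzero elements.

**The insoluble case.** Suppose $H^U$ has a normal subgroup as in (T4); the case of $H^W$ is symmetric. An element trivial on $W$ and fixing some $u\ne0$ is trivial on $N$, and then on $U$. So the kernel on $W$ is a normal $p'$-subgroup of $H^U$, and is therefore cyclic. It follows that the last term $S$ of the derived series of $H$ is quasisimple, with $U$ and $W$ as natural modules.

If $S$ is trivial on $N$, then $\Lambda\subseteq\operatorname{Hom}_S(U,W^*)\cong\mathbb F_q$. Identify $W$ with the $\mathbb F_q$-dual of $U$. Every member of $\Lambda$ then has the form $\operatorname{Tr}(c\,u\cdot w)$, which gives 7(a).

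Otherwise $N$ is also a natural module by (T4), so $|N|=k$ and $f$ defines a semifield plane. Lemma 2 gives $S=SL_2(q)$. Extending scalars yields a nonzero invariant trilinear form on three Frobenius twists of the 2-dimensional module. If two twists differ, their tensor product is irreducible of dimension 4 by Steinberg's theorem, so no such form exists. If all three agree, the diagonal torus has no trivial weight on their tensor product, since $q$ is large. So this case does not occur.

**The one-dimensional case.** It remains to take $U=W=F=\mathbb F_{p^d}$, with $H$ acting semilinearly on both. Let $T$ be the normal subgroup acting by pairs of scalars $(x,y)$. Its index is at most $d^2$, so each projection has order at least $(k-1)/d^2$ and generates $F$.

A transitive linear group is primitive. So by Clifford's theorem $T$ generates a field $E$ of endomorphisms of $\Lambda$. Write bilinear forms uniquely as
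$$\sum_{i\in\mathbb Z/d}\operatorname{Tr}(a_iu^{p^i}w),$$
and let $I$ be the set of $i$ for which $a_i$ is not identically zero on $\Lambda$. The pair $(x,y)$ multiplies $a_i$ by $x^{p^i}y$. For $i\in I$, this character comes from a field embedding $E\to F$.

After a Frobenius twist of $U$, assume $0\in I$. If $I=\{0\}$ we have 7(a), with $m=1$.

Suppose $0\ne i\in I$. The elements $x^{p^i-1}$ lie in the copy of $E$ in $F$. They form a group of order at least $(k-1)/(d^2(p^g-1))$, where $g=\gcd(i,d)$. If $g\le d/3$, this order exceeds $\sqrt k$. If $g=d/2$, it exceeds $k^{1/3}$ and divides $\sqrt k+1$. In either case the group lies in no proper subfield.

So $E\cong F$, and $\Lambda$ is one-dimensional over $E$ because $|\Lambda|\le k$. Identify $E$ with $F$ so that $(x,y)$ acts as $t=xy$. For $i\in I$ there is then $m_i\in\mathbb Z/d$ such that
$$x^{p^i}y=t^{p^{m_i}}\quad\text{on }T,\qquad f(u,w)=\sum_{i\in I}\bigl(c_iu^{p^i}w\bigr)^{p^{-m_i}},$$
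with $m_0=0$ and suitable constants $c_i\neq0$. For $i\ne0$ we have $m_i\ne0,i$, since both projections of $T$ generate $F$. If $|I|=2$, this is 7(b).

Suppose finally that $0,i,j$ are distinct members of $I$. Put $m=m_i$ and $n=m_j$. Eliminating $t$ from $x^{p^i-1}=t^{p^m-1}$ and $x^{p^j-1}=t^{p^n-1}$ shows that the order of the first projection of $T$ divides
$$(p^{i+n}+p^j+p^m)-(p^{j+m}+p^i+p^n).$$
This remains true if all exponents are shifted equally and reduced modulo $d$. Six residues leave a cyclic gap of at least $d/6$, so we may put all exponents in $[0,5d/6]$. The expression then has absolute value at most $3k^{5/6}<(k-1)/d^2$, so it is zero.

Two sums of three powers of $p$ agree only if their exponent multisets agree, or if $p=2$ and the multisets are $\{a,a,b+1\}$ and $\{b,b,a+1\}$. Our two triples have equal sums modulo $d$, so in the second case $a\equiv b$. In both cases
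$$\{i+n,\ j,\ m\}=\{j+m,\ i,\ n\}\pmod d.$$
But $j$ differs from each of $j+m$, $i$ and $n$. This contradiction completes the proof of Theorem A. ∎

## References

[A1] M. R. Alfuraidan, Antipodal distance-transitive covers with primitive quotient of diameter two, *Discrete Math.* 313 (2013).

[A2] M. R. Alfuraidan, Bipartite distance-transitive doubles with primitive halved of diameter two, *Graphs Combin.* 29 (2013).

[AH1] M. R. Alfuraidan, J. I. Hall, Smith's theorem and a characterization of the 6-cube as distance-transitive graph, *J. Algebraic Combin.* 24 (2006).

[AH2] M. R. Alfuraidan, J. I. Hall, Imprimitive distance-transitive graphs with primitive core of diameter at least 3, *Michigan Math. J.* 58 (2009).

[vB] J. van Bon, Finite primitive distance-transitive graphs, *European J. Combin.* 28 (2007).

[vBB] J. van Bon, A. E. Brouwer, The distance-regular antipodal covers of classical distance-regular graphs, in *Combinatorics (Eger, 1987)*.

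[vBC] J. van Bon, A. M. Cohen, Linear groups and distance-transitive graphs, *European J. Combin.* 10 (1989).

[BCN] A. E. Brouwer, A. M. Cohen, A. Neumaier, *Distance-Regular Graphs*, Springer, 1989.

[BVM] A. E. Brouwer, H. Van Maldeghem, *Strongly Regular Graphs*, Cambridge, 2022.

[DD] A. Daneshkhah, A. Devillers, A classification of graphs whose subdivision graphs are locally $G$-distance transitive, arXiv, 2011.

[DGLP] A. Devillers, M. Giudici, C. H. Li, C. E. Praeger, Locally $s$-distance transitive graphs and pairwise transitive designs, arXiv:1308.0401.

[DP] A. Devillers, C. E. Praeger, Pairwise transitive 2-designs, arXiv:1405.3030.

[FILM] B. Fernández, F. Ihringer, S. Lato, A. Munemasa, New constructions of distance-biregular graphs, arXiv:2504.21488.

[GLP] C. D. Godsil, R. A. Liebler, C. E. Praeger, Antipodal distance transitive covers of complete graphs, *European J. Combin.* 19 (1998).

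[GS] C. D. Godsil, J. Shawe-Taylor, Distance-regularised graphs are distance-regular or distance-biregular, *J. Combin. Theory Ser. B* 43 (1987).

[Gu] R. M. Guralnick, Subgroups of prime power index in a simple group, *J. Algebra* 81 (1983).

[He] J. Hemmeter, Distance-regular graphs and halved graphs, *European J. Combin.* 7 (1986).

[Hu] J.-J. Huang, On distance transitive graphs and 4-geodesic transitive graphs, arXiv:2512.22013.

[Hua] P. C. Hua, Geodesic-transitive graphs with large diameter, arXiv:2603.04935.

[ILPP] A. A. Ivanov, R. A. Liebler, T. Penttila, C. E. Praeger, Antipodal distance-transitive covers of complete bipartite graphs, *European J. Combin.* 18 (1997).

[Ka] W. M. Kantor, Classification of 2-transitive symmetric designs, *Graphs Combin.* 1 (1985).

[KL] P. Kleidman, M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge, 1990.

[Li1] M. W. Liebeck, On the orders of maximal subgroups of the finite classical groups, *Proc. London Math. Soc.* 50 (1985).

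[Li2] M. W. Liebeck, The affine permutation groups of rank three, *Proc. London Math. Soc.* 54 (1987).

[LPS] M. W. Liebeck, C. E. Praeger, J. Saxl, Distance transitive graphs with symmetric or alternating automorphism group, *Bull. Austral. Math. Soc.* 35 (1987).

[PSY] C. E. Praeger, J. Saxl, K. Yokoyama, Distance transitive graphs and finite simple groups, *Proc. London Math. Soc.* 55 (1987).

[Py] L. Pyber, A bound for the diameter of distance-regular graphs, *Combinatorica* 19 (1999).

[Se] G. M. Seitz, Small rank permutation representations of finite Chevalley groups, *J. Algebra* 28 (1974).

[Sk] S. V. Skresanov, On 2-closures of rank 3 groups, arXiv:2007.14696.
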